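\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\db}{\bar\partial}
\newcommand{\cO}{\mathcal O}
\newcommand{\CP}{\mathbb{CP}^1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{On the Gillet--Soul\'e conjecture and multi-particle Moser--Trudinger inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the conjecture of Gillet and Soul\'e on upper bounds for regularized determinants. On any compact Riemann surface, the logarithm of the determinant of the $\db$-Laplacian of a Hermitian holomorphic vector bundle is at most a constant times the rank, whatever the metric, the holomorphic structure and the degree. On $\CP$ we find the exact maximum for every vector bundle. In every higher dimension the conjecture fails, for every manifold, every bundle and every form degree.
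\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a compact connected complex manifold of dimension $d$ with a fixed Hermitian metric, and let $E\neq0$ be a holomorphic vector bundle over $X$ with a smooth Hermitian metric $h$. For $1\le q\le d$, let $D_q(E,h)$ be the zeta-regularized determinant of the $\db$-Laplacian on the $\db$-exact $(0,q)$-forms with values in $E$. On a curve we write $D=D_1$. This is the regularized product of the positive eigenvalues of $\db^*\db$ on sections.

In \cite{GS1,GS2}, Gillet and Soul\'e proposed the following, for projective $X$.

\begin{conjecture}[Gillet--Soul\'e]\label{conj}
$D_q(E,h)$ is bounded from above by a constant independent of $h$.
\end{conjecture}

The conjecture comes from Arakelov geometry, where it would bound the arithmetic Betti numbers from below. A stronger form \cite[\S1.2.4]{GS2} asks for a constant that depends only on the smooth bundle underlying $E$.

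Gillet and Soul\'e proved Conjecture \ref{conj} for line bundles on curves with $\dim H^0+\dim H^1\le2$, and for rotation invariant metrics on line bundles over $\CP$. Fang \cite{Fa} removed the symmetry assumption on $\CP$, viewing the bound as a multi-particle Moser--Trudinger inequality. He conjectured that the Fubini--Study metric is the maximizer. Berman \cite{Be1} proved this in a sharper form, and also found the maximizer for line bundles of degree one on an elliptic curve. In positive genus, the inequality of \cite{Be2} has the asymptotically correct coefficient of the Dirichlet energy, but that coefficient is slightly too large to give Conjecture \ref{conj}. In higher dimensions, \cite{Be1,Ha} bound the analytic torsion on certain classes of positively curved metrics. To our knowledge, the conjecture has remained open for general line bundles in positive genus, for bundles of higher rank, and for $d\ge2$.

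Our first result proves it for all curves, with more uniformity than the strong form asks for.

\begin{theorem}\label{curves}
Let $X$ be a compact Riemann surface of genus $g$ with a fixed metric of area $v$, and put $\kappa=e^2(2g+3)v$. There is a constant $C_0$, depending only on $X$ and its metric, such that every Hermitian holomorphic vector bundle $(E,h)$ of rank $r$ satisfies
\begin{equation}\label{main}
\log D(E,h)\le C_0r+\frac12\sum_{i=0,1}k_i\log\frac{\kappa r}{k_i}\le\Big(C_0+\frac{\kappa}{e}\Big)r .
\end{equation}
Here $k_i=\dim H^i(X,E)$, and a term with $k_i=0$ is read as zero.
\end{theorem}

The coefficient $\frac12$ cannot be increased, since high powers of a positively curved line bundle have $\log D=-\frac12k_0\log k_0+O(k_0)$ by \cite{BV}. We do not determine the best $C_0$, nor the maximizers in positive genus. On the sphere we obtain the exact answer. Recall that every holomorphic bundle on $\CP$ is a sum of line bundles.

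\begin{theorem}\label{sphere}
Give $\CP$ the round metric. Let $E=\cO(a_1)\oplus\dots\oplus\cO(a_r)$, and let $h_0$ be the direct sum of the Fubini--Study metrics. Then $D(E,h)\le D(E,h_0)$ for every $h$. Equality holds if and only if $h$ is the pull-back of $h_0$ by a holomorphic automorphism of $E$.
\end{theorem}

The case $r=1$ is Berman's theorem. Our proof is different from his, and follows the pattern of Szeg\"o's inequality on the circle: we show that the Toeplitz determinants are monotone in the degree. This also answers a question raised in \cite[\S5.1]{Fa}; see Corollary \ref{szego}.

Finally, curves are the only manifolds on which the conjecture holds.

\begin{theorem}\label{higher}
Let $d\ge2$. For every $X$, every $(E,h_0)$ and every $1\le q\le d$,
\[
\sup_{\varphi\in C^\infty(X,\mathbb R)}D_q(E,e^\varphi h_0)=+\infty .
\]
The functions $\varphi$ may be taken to have support in any given nonempty open set.
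\end{theorem}

Section 2 fixes notation and collects the known formulas that we use. Theorems \ref{curves}, \ref{sphere} and \ref{higher} are proved in Sections 3, 4 and 5 respectively.

\section{Set-up}

We use the normalizations of \cite{GS2}. The metric of $X$ is given by the form $\mu=\frac{\sqrt{-1}}{2\pi}\sum g_{i\bar j}\,dz_i\wedge d\bar z_j$, and the volume form is $dv=\mu^d/d!$. The $d\bar z_i$ are orthonormal where $g_{i\bar j}=\delta_{ij}$. Let $\Delta_p=\db\db^*+\db^*\db$ on $A^{0,p}(E)$, and let $B^q=\db A^{0,q-1}(E)$. By Hodge theory,
\begin{equation}\label{hodge}
\Theta(u):=\Tr\big(e^{-u\Delta_q}|_{B^q}\big)=\sum_{p<q}(-1)^{q-1-p}\big(\Tr e^{-u\Delta_p}-\dim H^p(X,E)\big).
\end{equation}
Put $\zeta(s)=\Gamma(s)^{-1}\int_0^\infty\Theta(u)u^{s-1}du$, so that $\log D_q=-\zeta'(0)$. If $\Theta(u)=\sum_{l=0}^dc_lu^{l-d}+O(u)$ as $u\to0$, then $\zeta(0)=c_d$ and
\begin{equation}\label{mellin}
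\zeta'(0)=\int_0^1\Big(\Theta-\sum_{l}c_lu^{l-d}\Big)\frac{du}u+\int_1^\infty\Theta\,\frac{du}u-\sum_{l<d}\frac{c_l}{d-l}-\Gamma'(1)c_d .
\end{equation}

From here until Section 5, $X$ is a curve and $v=\int_X\mu$. Let $E^\vee=K_X\otimes E^*$, with the induced metric $h^\vee$. Serre duality gives $\dim H^0(E^\vee)=\dim H^1(E)$ and $D(E^\vee,h^\vee)=D(E,h)$. We write $\chi(E)=\deg E+(1-g)\rk E$. We denote by $\Omega_h$ the Chern curvature multiplied by $\sqrt{-1}/2\pi$, and by $\Gr(E,h)$ the $L^2$ Gram determinant of a fixed basis of $H^0(E)$. Endomorphisms carry the pointwise Hilbert--Schmidt norm.

We use two known results.

\begin{proposition}[Anomaly formula; \cite{BGS,Do2}]
Let $h_t$ be a smooth path of metrics, with $\dot h_t=h_t(T_t\,\cdot,\cdot)$. Then
\begin{equation}\label{anomaly}
\frac d{dt}\log\frac{D(E,h_t)}{\Gr(E,h_t)\Gr(E^\vee,h_t^\vee)}=-\int_X\tr\Big[T_t\Big(\Omega_{h_t}+\tfrac12c_1(TX,\mu)\Big)\Big].
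\end{equation}
\end{proposition}

\begin{theorem}[Quillen \cite{Qu}]\label{quillen}
Let $G$ be a Hermitian holomorphic bundle with $\chi(G)=0$. Let $\beta\in A^{0,1}(\operatorname{End}G)$, and put $\db_z=\db+z\beta$ for $z\in\mathbb C$. There is an entire function $f$ such that
\[
\det(\db_z^*\db_z)=e^{-|z|^2\|\beta\|^2}|f(z)|^2 .
\]
The left side is the regularized determinant if $\db_z$ is invertible, and is zero otherwise.
\end{theorem}

The next lemma is a special case of the behavior of Quillen metrics in exact sequences \cite{BGS}. We include its short proof.

\begin{lemma}\label{extension}
Let $0\to E'\to E\to E''\to0$ be exact, with $H^1(E')=0$ and $H^0(E'')=0$. Let $h',h''$ be the metrics induced by $h$, and let $\beta\in A^{0,1}(\operatorname{Hom}(E'',E'))$ be the second fundamental form. Then
\[
D(E,h)=e^{-\|\beta\|^2}D(E',h')\,D(E'',h'').
\]
\end{lemma}

\begin{proof}
Split $E=E'\oplus E''$ smoothly and orthogonally, and put $h_t=h'\oplus e^th''$. Then $T_t=T$ is the projection onto the second summand. Since $H^0(E)=H^0(E')$, the determinant $\Gr(E,h_t)$ is constant. Since $H^0(E^\vee)=H^0(E''^\vee)$ has dimension $-\chi(E'')$, the determinant $\Gr(E^\vee,h_t^\vee)$ is proportional to $e^{t\chi(E'')}$. The Gauss--Codazzi equation gives
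\begin{equation}\label{codazzi}
\int_X\tr(T\Omega_{h_t})=\deg E''-e^{-t}\|\beta\|^2 .
\end{equation}
Hence $\frac d{dt}\log D(E,h_t)=e^{-t}\|\beta\|^2$, by (\ref{anomaly}).

The operator $\db$ of $(E,h_t)$ is unitarily equivalent to
$\left(\begin{smallmatrix}\db'&e^{-t/2}\beta\\0&\db''\end{smallmatrix}\right)$
on the fixed Hermitian bundle $E'\oplus E''$. Its kernel has the same dimension for all $t\le\infty$, so $D(E,h_t)\to D(E',h')D(E'',h'')$ as $t\to\infty$. Now integrate over $[0,\infty)$.
\end{proof}

\section{Boundedness of the determinant on a curve}

We first treat bundles without cohomology. For a general $E$, we then deform the holomorphic structure of $E\oplus E^\vee$ so as to remove its cohomology, and recover $D(E,h)^2$ from a Taylor coefficient of the function $f$ in Theorem \ref{quillen}.

\begin{proposition}\label{acyclic}
There is a constant $C_0=C_0(X,\mu)$ such that $\log D(G,h)\le C_0\rk G$ whenever $H^0(G)=H^1(G)=0$.
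\end{proposition}

The proof reduces to flat unitary bundles by the convexity argument of Donaldson \cite{Do2}. For flat bundles, bounds linear in the rank go back to Selberg and Miyaoka; see \cite[Proposition 3]{So}.

\begin{proof}
Every subbundle $G'\subset G$ has $H^0(G')=0$, hence $\chi(G')\le0$. If $\chi(G')=0$ for some $G'\ne0,G$, then neither $G'$ nor $G/G'$ has cohomology, and Lemma \ref{extension} gives $D(G)\le D(G')D(G/G')$. By induction on the rank, we may therefore assume that $\chi(G')<0$ for all such $G'$. In other words, $G$ is stable of slope $g-1$.

Fix a square root $S$ of $K_X$, with the metric induced by $\mu$. The bundle $V=G\otimes S^{-1}$ is stable of degree zero. By the Narasimhan--Seshadri theorem \cite{NS,Do1}, it has a flat Hermitian metric. The corresponding metric $h_0$ on $G$ satisfies $\Omega_{h_0}+\frac12c_1(TX,\mu)=0$. Write $h=h_0(e^T\cdot,\cdot)$ with $T$ self-adjoint, and let $h_t=h_0(e^{tT}\cdot,\cdot)$. There are no Gram determinants in (\ref{anomaly}), so the derivative of $\log D(G,h_t)$ vanishes at $t=0$. Since $\dot\Omega_{h_t}=\frac{\sqrt{-1}}{2\pi}\db\partial_{h_t}T$, the second derivative is $-\|\db T\|_{h_t}^2\le0$. Thus $D(G,h)\le D(G,h_0)$.

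Let $R=\rk G$, and let $\rho:\pi_1(X)\to U(R)$ be the holonomy of $V$. Let $\tilde K_u$ be the heat kernel of the pull-back of $S$ to the universal cover, and let $\mathcal F$ be a fundamental domain. The heat trace of $(G,h_0)$ is
\[
\Theta(u)=\sum_{\gamma\in\pi_1(X)}\tr\rho(\gamma)\int_{\mathcal F}\tilde K_u(x,\gamma x)\,\mu ,
\]
where fibers of $S$ are identified by the deck transformations. The term $\gamma=1$ is $R(a/u+a'+O(u))$. Since $|\tr\rho(\gamma)|\le R$, the Gaussian bound for $\tilde K_u$ shows that the other terms add up to $O(Re^{-c/u})$ for $u\le1$. All these constants depend only on $(X,\mu,S)$. Finally, the second integral in (\ref{mellin}) is positive, so $-\zeta'(0)\le C_0R$.
\end{proof}

\begin{lemma}\label{cauchy}
Let $\chi(G)=0$ and $\beta\in A^{0,1}(\operatorname{End}G)$. Let $\hat\beta:\ker\db\to\ker\db^*$ be multiplication by $\beta$ followed by orthogonal projection. Then, computing $\det\hat\beta$ in orthonormal bases,
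\[
D(G,h)\,|\det\hat\beta|^2\le\exp\big(C_0\rk G+\|\beta\|^2\big).
\]
\end{lemma}

\begin{proof}
Let $k=\dim\ker\db=\dim\ker\db^*$, and let $f$ be as in Theorem \ref{quillen}. On a curve each $\db_z$ defines a holomorphic structure. So Proposition \ref{acyclic} gives $|f(z)|^2\le\exp(C_0\rk G+\|\beta\|^2)$ for $|z|=1$.

Let $z\to0$ through real values, and apply first order perturbation theory to $\db_z+\db_z^*$. The $k$ smallest singular values of $\db_z$ are $|z|\sigma_j+O(z^2)$, where the $\sigma_j$ are the singular values of $\hat\beta$. The other eigenvalues of $\db_z^*\db_z$ stay away from zero, and their regularized product tends to $D(G,h)$. Therefore
\[
|f(z)|^2=|z|^{2k}\big(D(G,h)|\det\hat\beta|^2+o(1)\big).
\]
The lemma is Cauchy's estimate for the $k$-th Taylor coefficient of $f$.
\end{proof}

We now need a $\beta$ of small norm for which $\det\hat\beta$ is large, uniformly in $h$. This is provided by the following key lemma.

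\begin{lemma}\label{key}
Let $E$ have rank $r$, and let $s_1,\dots,s_k$ be an orthonormal basis of $H^0(E)$, with $k\ge1$. There is a smooth section $w$ of $E\otimes E$ such that $\|w\|^2=k$ and
\[
\big|\det\big(\langle s_i\otimes s_j,w\rangle_{L^2}\big)_{i,j}\big|^2\ge\Big(\frac{k}{e(2g+3)vr}\Big)^k .
\]
\end{lemma}

\begin{proof}
Let $W\subset H^0(E\otimes E)$ be the span of the sections $s_i\otimes s_j$, and let $N=\dim W$. We first show that
\begin{equation}\label{dimW}
N\le(2g+2)rk .
\end{equation}
The subsheaf $F\subset E$ generated by the $s_i$ is locally free, of some rank $p\le\min(r,k)$. By Riemann--Roch, $\deg F\le k+p(g-1)$. The bundle $F\otimes F$ is globally generated. It therefore contains $\cO^{p^2}$ as a subsheaf, with a torsion quotient of length $\deg(F\otimes F)=2p\deg F$. Hence
\[
N\le\dim H^0(F\otimes F)\le p^2+2p\deg F\le2pk+(2g-1)p^2,
\]
which gives (\ref{dimW}).

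Next consider the Slater determinant on $X^k$,
\[
\Psi(x_1,\dots,x_k)=\sum_{\sigma\in S_k}\operatorname{sgn}(\sigma)\,s_{\sigma(1)}(x_1)\otimes\dots\otimes s_{\sigma(k)}(x_k).
\]
It satisfies $\int_{X^k}|\Psi|^2=k!$. Let $\Phi=\Psi\otimes\Psi$ be its pointwise square. Group the two factors that lie over each $x_j$. Then $\Phi$ is an element of $W^{\otimes k}$, and it is symmetric because $\Psi$ is antisymmetric. Expanding both factors, we find for $w\in W$ that
\[
\langle\Phi,w^{\otimes k}\rangle=k!\,\det\big(\langle s_i\otimes s_j,w\rangle\big).
\]
By the Cauchy--Schwarz inequality,
\[
\|\Phi\|^2=\int_{X^k}|\Psi|^4\ge(k!)^2v^{-k}.
\]
The group $U(W)$ acts irreducibly on $\operatorname{Sym}^kW$. By Schur's lemma, the mean of $|\langle\Phi,w^{\otimes k}\rangle|^2$ over the unit sphere of $W$ equals $\|\Phi\|^2/\dim\operatorname{Sym}^kW$. Moreover, by (\ref{dimW}),
\[
\dim\operatorname{Sym}^kW=\binom{N+k-1}k\le\Big(\frac{e(N+k)}k\Big)^k\le\big(e(2g+3)r\big)^k .
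\]
So some unit vector $w$ has $|\det(\langle s_i\otimes s_j,w\rangle)|^2\ge(e(2g+3)vr)^{-k}$. Multiply it by $\sqrt k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
Let $G=E\oplus E^\vee$. Then $\chi(G)=0$ and $D(G)=D(E,h)^2$. The tensor $\omega=g_{1\bar1}\,dz\otimes d\bar z$ is a globally defined $K_X$-valued $(0,1)$-form of pointwise norm one. By Serre duality, $s\mapsto *s=h(\cdot,s)\,\omega$ is an antilinear isometry of $H^0(E)$ onto the harmonic forms in $A^{0,1}(E^\vee)$.

Take $w$ from Lemma \ref{key}, or $w=0$ if $k_0=0$. Define $\beta_0\in A^{0,1}(\operatorname{Hom}(E,E^\vee))$ pointwise by $\beta_0s=\langle s\otimes\cdot\,,w\rangle\,\omega$. Then
\[
\|\beta_0\|^2=k_0,\qquad\langle\beta_0s_i,*s_j\rangle_{L^2}=\langle s_i\otimes s_j,w\rangle_{L^2}.
\]
The same construction for $E^\vee$ gives $\beta_1\in A^{0,1}(\operatorname{Hom}(E^\vee,E))$ with $\|\beta_1\|^2=k_1$. Put $\beta=\beta_0+\beta_1$, so that $\|\beta\|^2=k_0+k_1$. The map $\hat\beta$ is the direct sum of two square blocks, $H^0(E)\to H^1(E^\vee)$ and $H^0(E^\vee)\to H^1(E)$. Lemmas \ref{cauchy} and \ref{key} therefore give
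\[
D(E,h)^2\prod_{i=0,1}\Big(\frac{k_i}{e(2g+3)vr}\Big)^{k_i}\le e^{2C_0r+k_0+k_1}.
\]
This is the first inequality in (\ref{main}). The second follows from $x\log(\kappa r/x)\le\kappa r/e$ for $x>0$.
\end{proof}

\begin{remark}
For a line bundle $L$ and $h=e^\varphi h_0$, integrating (\ref{anomaly}) turns Theorem \ref{curves} into a multi-particle Moser--Trudinger inequality in every genus:
\[
\log\big(\Gr(L,h)\Gr(L^\vee,h^\vee)\big)\le\tfrac12\|\db\varphi\|^2+\int_X\varphi\,\big(\Omega_{h_0}+\tfrac12c_1(TX,\mu)\big)+C,
\]
with $C$ independent of $\varphi$.
\end{remark}

\section{The standard metric is a global maximum}

In this section $X=\CP$ and $\mu$ is the Fubini--Study form of area one, so that $\frac12c_1(TX,\mu)=\mu$. Rescaling $\mu$ does not affect Theorem \ref{sphere}, because $\zeta(0)$ is independent of $h$. Let $z_0,z_1$ be the standard sections of $\cO(1)$, with $|z_0|^2+|z_1|^2=1$ pointwise.

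Until the proof of Theorem \ref{sphere}, assume that $a_1\ge\dots\ge a_r\ge-1$. Then $H^1(E(n))=0$ for all $n\ge0$. A metric on $E$ induces one on $E(n)=E\otimes\cO(n)$. We write $H_n=H^0(E(n))$ and
\[
A_n(h)=\log D(E(n),h)-\log D(E(n),h_0).
\]
Join $h_0$ to $h_1=h$ by a path $h_t$. By (\ref{anomaly}),
\begin{equation}\label{An}
A_n(h)=\log\frac{\Gr(E(n),h)}{\Gr(E(n),h_0)}-(n+1)\int_X\log\det(h_0^{-1}h)\,\mu-M(h),
\end{equation}
where $M(h)=\int_0^1\int_X\tr(T_t\Omega_{h_t})\,dt$ is Donaldson's functional.

\begin{lemma}\label{limit}
$A_n(h)\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Let $\rho_n(x)=\sum s(x)\otimes s(x)^*\in\operatorname{End}E_x$, where $s$ runs over an orthonormal basis of $H_n$. The Bergman kernel expansion \cite[Theorems 1.1 and 1.3]{DLM} states that
\begin{equation}\label{bergman}
\rho_n=(n+1)\operatorname{Id}+\Omega_h/\mu+O(1/n),
\end{equation}
uniformly on $X$ and on $C^\infty$-bounded families of metrics. The logarithmic derivative of $\Gr(E(n),h_t)$ is $\int\tr(T_t\rho_n)\mu$, with $\rho_n$ computed for $h_t$. Hence $\frac d{dt}A_n(h_t)=O(1/n)$.
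\end{proof}

\begin{proposition}\label{concave}
$A_{n+1}(h)-2A_n(h)+A_{n-1}(h)\le0$ for all $n\ge1$.
\end{proposition}

\begin{proof}
Since $H^1(E(n-1))=0$, the Euler sequence gives an exact sequence
\[
0\to H_{n-1}\xrightarrow{\ \iota\ }H_n\oplus H_n\xrightarrow{\ \pi\ }H_{n+1}\to0,
\]
where $\iota(s)=(-z_1s,z_0s)$ and $\pi(s,s')=z_0s+z_1s'$. The map $\iota$ is an isometry for every $h$. Put $Y=Y(h)=\pi\pi^*$. Its determinant is the ratio of the Gram determinants on $H_{n+1}$ for the $L^2$ norm and for the quotient norm. So
\[
\det Y=c_n\,\frac{\Gr(E(n+1),h)\Gr(E(n-1),h)}{\Gr(E(n),h)^2},
\]
with $c_n$ independent of $h$. The last two terms of (\ref{An}) are affine in $n$. Therefore
\begin{equation}\label{second}
A_{n+1}(h)-2A_n(h)+A_{n-1}(h)=\log\det Y(h)-\log\det Y(h_0).
\end{equation}

Let $E^j=\cO(a_1)\oplus\dots\oplus\cO(a_j)$, $H_n^j=H^0(E^j(n))$ and $n_j=a_j+n+1$. Then $n_1\ge\dots\ge n_r\ge1$. Let $P_j$ be the orthogonal projection of $H_{n+1}$ onto $H_{n+1}^j$, with $P_0=0$. The projection $Q_j=P_j-P_{j-1}$ has rank $n_j+1$.

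Let $s$ run over an orthonormal basis of $H_n$ that contains one of $H_n^j$. Multiplication by $z_i$ maps $H_n^j$ into $H_{n+1}^j$, and $\|z_0s\|^2+\|z_1s\|^2=1$. Hence
\begin{equation}\label{major}
\delta_j:=\tr(P_jY)-(n_1+\dots+n_j)=\sum_{s\perp H_n^j}\ \sum_{i=0,1}\|P_j(z_is)\|^2\ge0,
\end{equation}
and $\delta_0=\delta_r=0$. Now put $Y^0=\sum_j\frac{n_j}{n_j+1}Q_j$. By the concavity of $\log\det$ and summation by parts,
\begin{align}
\log\det Y-\log\det Y^0&\le\tr\big((Y^0)^{-1}Y\big)-\dim H_{n+1}\notag\\
&=\sum_{j=1}^r\Big(1+\frac1{n_j}\Big)(\delta_j-\delta_{j-1})
=\sum_{j<r}\Big(\frac1{n_j}-\frac1{n_{j+1}}\Big)\delta_j\le0.\label{abel}
\end{align}
The number $\det Y^0$ does not depend on $h$. For $h=h_0$, the operator $Y$ preserves the sections of each summand and commutes with $SU(2)$. It is thus a scalar on each $H^0(\cO(a_j+n+1))$, with trace $n_j$, so $Y(h_0)=Y^0$. The proposition follows from (\ref{second}) and (\ref{abel}).
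\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
Suppose first that all $a_j\ge-1$. A concave sequence with a finite limit is non-decreasing. So Lemma \ref{limit} and Proposition \ref{concave} give
\begin{equation}\label{monotone}
A_0(h)\le A_1(h)\le A_2(h)\le\dots\le0 .
\end{equation}
The bound $A_0(h)\le0$ is the desired inequality.

Assume that $A_0(h)=0$. Then all $A_n(h)$ vanish, and equality holds in (\ref{abel}) for all $n\ge1$. This forces $Y=Y^0$, and $\delta_j=0$ whenever $a_j>a_{j+1}$.

Fix such a $j$, and let $U_n$ be the orthogonal complement of $H_n^j$ in $H_n$. By (\ref{major}), $z_iU_n\subset U_{n+1}$ for $n\ge1$. Hence, for $s\in H_1^j$, $s'\in U_1$ and $p,p'\in H^0(\cO(l))$ with $l\ge0$,
\[
\int_X\langle p,p'\rangle\,h(s,s')\,\mu=0 .
\]
By the Stone--Weierstrass theorem, the functions $\langle p,p'\rangle$ span a dense subspace of $C(X)$. So $h(s,s')=0$ at every point. Now $H_1^j$ generates $E^j(1)$, and $U_1$ generates the quotient $(E/E^j)(1)$. Thus the pointwise orthogonal complement of $E^j(1)$ is spanned by holomorphic sections, and $(E,h)$ splits holomorphically and orthogonally.

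Since $\log D$ is additive, we are reduced to $E=\cO(a)^{\oplus r}$. In this case $Y=\frac{a+n+1}{a+n+2}\operatorname{Id}$. The integral kernel of $Y=\sum_{s,i}(z_is)\otimes(z_is)^*$ equals $\rho_n$ on the diagonal, while that of the identity of $H_{n+1}$ equals $\rho_{n+1}$. So $\rho_n/(a+n+1)$ is independent of $n\ge1$. Comparing with (\ref{bergman}), we get $\Omega_h=a\mu\operatorname{Id}$. Then $E(-a)$ is flat and has a global parallel orthonormal frame. This frame gives the required automorphism. The converse is clear.

If all $a_j\le-2$, apply the case just proved to $E^\vee=\bigoplus\cO(-2-a_j)$. In general, let $E'$ be the sum of the $\cO(a_j)$ with $a_j\ge-1$, and let $E''=E/E'$. Lemma \ref{extension} applies and gives
\[
D(E,h)=e^{-\|\beta\|^2}D(E',h')D(E'',h'')\le D(E,h_0).
\]
Equality requires that $\beta=0$, so that $E$ splits holomorphically and orthogonally, and that $h'$ and $h''$ be standard up to automorphisms.
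\end{proof}

For the trivial bundle, a metric is a smooth function $h$ with values in the positive definite $r\times r$ matrices. Let $\alpha_0,\dots,\alpha_n$ be an orthonormal basis of $H^0(\cO(n))$, and define the block Toeplitz determinant
\[
B_n(h)=\log\det\Big(\int_X\langle\alpha_i,\alpha_j\rangle\,h\,\mu\Big)_{0\le i,j\le n}.
\]
For $r=1$ and $h=e^\varphi$, this is the functional $B_n(\varphi)$ of \cite{Fa}, and $M(h)=\frac12\|\db\varphi\|^2$. Formula (\ref{An}), Lemma \ref{limit} and Proposition \ref{concave} give the following analogue of Szeg\"o's theorem.

\begin{corollary}\label{szego}
The sequence $B_n(h)-(n+1)\int_X\log\det h\,\mu$ is concave and non-decreasing in $n\ge0$, and converges to $M(h)$. In particular,
\begin{equation}\label{matrixMT}
B_n(h)\le M(h)+(n+1)\int_X\log\det h\,\mu ,
\end{equation}
with equality if and only if $h$ is constant.
\end{corollary}

\begin{remark}
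For $r=1$, Berman \cite{Be1} proved (\ref{matrixMT}) with $\frac{n+1}{n+2}M(h)$ in place of $M(h)$. For $r\ge2$ the coefficient $1$ is optimal, even up to an additive constant. Indeed, take the metrics $h_t$ from the proof of Lemma \ref{extension} for the sequence $0\to\cO(-1)\to\cO^2\to\cO(1)\to0$. By (\ref{codazzi}), $M(h_t)\to\infty$. On the other hand $A_n(h_t)$ has a finite limit, because $\cO(n-1)\oplus\cO(n+1)$ and $\cO(n)^{\oplus2}$ have the same number of sections.
\end{remark}

\section{Unboundedness in higher dimensions}

We now prove Theorem \ref{higher}. Fix $d\ge2$ and $1\le q\le d$, and let $r=\rk E$. We use metrics whose curvature is very large, oscillates, and has rank at most two to leading order. The determinant is then governed by a constant curvature model. The computation for this model goes back to Heisenberg and Euler \cite{HE}; see \cite{Fr} for related growth estimates in four-dimensional electrodynamics. The semiclassical scheme is that of \cite{Bi,BV}. Since our curvature is degenerate and changes sign, we need a separate estimate for the small eigenvalues.

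\subsection{The model}
For $b\in\mathbb R^d$, give the trivial line bundle on Euclidean $\mathbb C^d$ the metric $\exp(-\sum b_i|w_i|^2)$. By Mehler's formula \cite[\S1.6]{MM}, the pointwise trace of its heat kernel on $(0,p)$-forms, relative to $dv$, is the coefficient of $\xi^p$ in
\[
\prod_{i=1}^d\frac{b_i(1+\xi e^{-ub_i})}{1-e^{-ub_i}}=\prod_{i=1}^d\Big[(1+\xi)\frac{b_i}2\coth\frac{ub_i}2+(1-\xi)\frac{b_i}2\Big].
\]
A factor with $b_i=0$ is $(1+\xi)/u$. Let $\vartheta(u;b)$ be the coefficient of $\xi^{q-1}$ in this product divided by $1+\xi$. It is the alternating sum of heat densities that corresponds to (\ref{hodge}).

Suppose that $b$ is bounded and has at most $m<d$ nonzero entries. Then $\vartheta(u;b)=O(u^{m-d})$ for $u\ge1$. Define
\[
Z(s;b)=\frac1{\Gamma(s)}\Big(\int_0^1+\int_1^\infty\Big)\vartheta(u;b)u^{s-1}du,
\]
where the first integral is continued meromorphically. Near $s=0$, the function $Z$ is holomorphic in $s$ and continuous in such $b$, and $Z'(0;b)$ is given by (\ref{mellin}). We have $Z(s;cb)=c^{d-s}Z(s;b)$ for $c>0$. The value $Z(0;b)$ is the constant term of $\vartheta$ at $u=0$, which is a homogeneous symmetric polynomial of degree $d$ in $b$.

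\begin{lemma}\label{sign}
Let $Z_m(s)$ be the mean of $Z(s;b)$ over the $2^m$ vectors with $b_1,\dots,b_m=\pm1$ and all other entries zero. There is $m\in\{1,2\}$, with $m=1$ if $d\le3$, such that
\begin{equation}\label{good}
Z_m(0)>0\ \text{ if $d$ is even},\qquad Z_m(0)=0>Z_m'(0)\ \text{ if $d$ is odd}.
\end{equation}
\end{lemma}

\begin{proof}
The mean of $\vartheta$ is $\binom{d-1}{q-1}u^{m-d}(\frac12\coth\frac u2)^m$. We have
\[
\tfrac12\coth\tfrac u2=\tfrac12+\sum_{l\ge1}e^{-lu},\qquad\big(\tfrac12\coth\tfrac u2\big)^2=\tfrac14+\sum_{l\ge1}le^{-lu}.
\]
A pure power of $u$ contributes nothing to $Z$. So, with $\zeta_R$ the Riemann zeta function,
\[
Z_1(s)=\binom{d-1}{q-1}\frac{\zeta_R(s-d+1)}{(s-1)(s-2)\cdots(s-d+1)},\qquad Z_2(s)=(s-d+1)Z_1(s),
\]
the second formula for $d\ge3$. At $s=0$, the function $Z_1$ is nonzero if $d$ is even, and has a simple zero if $d$ is odd. For $d\ge3$, $Z_1$ and $Z_2$ have opposite signs near $s=0$, so one of them satisfies (\ref{good}). For $d=2$ and $d=3$ it is $Z_1$, since $\zeta_R(-1)<0$ and $\zeta_R'(-2)<0$.
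\end{proof}

\subsection{The metrics}
Fix $m$ as in Lemma \ref{sign}. Choose a small coordinate ball $U$ in the given open set, such that $E$ is trivial near $\overline U$ and $\mu$ is Euclidean at the center. Let $\psi\in C_c^\infty(U)$ be nonnegative and not identically zero. Let $f$ be a smooth $1$-periodic function on $\mathbb R$ such that $|f''|\le1$, $f''(y+\frac12)=-f''(y)$, and $f''=\pm1$ outside a set of small measure in each period. Put $x_i=\operatorname{Re}z_i$ and
\[
\varphi_N=-4N\psi\sum_{i\le m}f(Nx_i),\qquad h_N=e^{\varphi_N}h_0,\qquad\lambda=N^3 .
\]
Then $F_{i\bar j}:=-\partial_i\partial_{\bar j}\varphi_N$ satisfies
\begin{equation}\label{curv}
F_{i\bar i}=N^3\psi f''(Nx_i)+O(N^2)\ \text{ for }i\le m,\qquad F_{i\bar j}=O(N^2)\ \text{ otherwise}.
\end{equation}
For $x\in U$ and $y\in(\mathbb R/\mathbb Z)^m$, let $b(x,y)$ be the list of eigenvalues of the Hermitian form $\sum_{i\le m}f''(y_i)|dz_i|^2$ relative to the metric of $X$ at $x$. Define
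\[
\mathcal Z(s)=\int_U\int Z\big(s;\psi(x)b(x,y)\big)\,dy\,dv=\int_U\psi(x)^{d-s}\int Z\big(s;b(x,y)\big)\,dy\,dv .
\]
If $d$ is odd, then $\int Z(0;b(x,y))\,dy=0$ for every $x$. Indeed, $Z(0;b)$ is odd in $b$, and translating $y$ by $(\frac12,\dots,\frac12)$ changes the sign of the form. If $U$ and the exceptional set of $f''$ are small enough, then $\int Z(s;b(x,y))\,dy$ and its derivative at $s=0$ are as close as we like to those of $Z_m$. We fix $f$, $U$ and $\psi$ in this way. By Lemma \ref{sign},
\begin{equation}\label{goodZ}
\mathcal Z(0)>0\ \text{ if $d$ is even},\qquad\mathcal Z(0)=0>\mathcal Z'(0)\ \text{ if $d$ is odd}.
\end{equation}

Let $\Theta_N(u)$ be the trace of $e^{-u\Delta_q/\lambda}$ on $B^q$ for the metric $h_N$. In what follows, constants do not depend on $N$.

\begin{lemma}\label{tail}
We have $\Theta_N(u)\le C\lambda^du^{m-d}$ for $1\le u\le N$, and
\[
\int_N^\infty\Theta_N(u)\frac{du}u\le C\lambda^dN^{m+1-d}.
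\]
\end{lemma}

\begin{proof}
The eigenvalues on $B^q$ are the min-max values of $\|\db s\|^2/\operatorname{dist}(s,\ker\db)^2$ on $A^{0,q-1}(E)/\ker\db$. If the squared norms change by factors between $K^{-1}$ and $K$, each eigenvalue changes by a factor between $K^{-2}$ and $K^2$. This has two consequences. First, since $|\varphi_N|\le CN$, the lowest eigenvalue of $\Delta_q/\lambda$ on $B^q$ is at least $e^{-CN}$. Second, for the first assertion we may assume that $\mu$ is Euclidean and $h_0$ is constant on $U$, provided we then prove that
\begin{equation}\label{flat}
\Tr e^{-u\Delta_q/\lambda}\le C\lambda^du^{-d}\max(1,u)^m\qquad(0<u\le N).
\end{equation}

Let $Q$ be the quadratic form of $\Delta_q$, and let $\nabla$ be the Chern connection of $h_N$. Let $s=\sum_Js_Jd\bar z_J$ be compactly supported in $U$. Integration by parts gives
\[
\|\nabla_is_J\|^2=\|\nabla_{\bar i}s_J\|^2+\int F_{i\bar i}|s_J|^2 .
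\]
In the Bochner--Kodaira identity for $Q(s)$, the terms $F_{i\bar j}$ with $i\ne j$ are $O(N^2)$ by (\ref{curv}). Hence
\[
Q(s)\ge\sum_{i=1}^dQ_i(s)-CN^2\|s\|^2,\qquad Q_i(s)=\sum_{J\not\ni i}\|\nabla_{\bar i}s_J\|^2+\sum_{J\ni i}\|\nabla_is_J\|^2 .
\]
Each $Q_i$ is nonnegative, and
\[
Q_i(s)\ge\tfrac14\big(\|\nabla_{\operatorname{Re}z_i}s\|^2+\|\nabla_{\operatorname{Im}z_i}s\|^2\big)-\tfrac12\sup|F_{i\bar i}|\,\|s\|^2 .
\]
Put $\eta=1/\max(1,u)$, and use $Q_i\ge\eta Q_i$ for $i\le m$. We get
\[
Q(s)\ge\tfrac14\big(\eta\|\nabla's\|^2+\|\nabla''s\|^2\big)-C(\eta N^3+N^2)\|s\|^2,
\]
where $\nabla'$ collects the first $2m$ real directions and $\nabla''$ the others. At time $t=u/\lambda$ we have $t(\eta N^3+N^2)\le2$. By the diamagnetic inequality, the heat trace of $Q$ in $U$ with Dirichlet conditions is therefore at most $C(\eta t)^{-m}t^{-(d-m)}$. This is the right side of (\ref{flat}).

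Choose smooth functions with $\theta_1^2+\theta_2^2=1$, $\theta_1\in C_c^\infty(U)$, and $\theta_2=0$ near $\operatorname{supp}\psi$. For every form $s$ on $X$, the localization formula gives
\[
Q(s)\ge Q(\theta_1s)+Q(\theta_2s)-C\|s\|^2 .
\]
On $\operatorname{supp}\theta_2$ the metric is $h_0$, whose heat trace is $O(t^{-d})$. The map $s\mapsto(\theta_1s,\theta_2s)$ is an isometry, so (\ref{flat}) follows by min-max.

Finally, the lower bound for the first eigenvalue gives
\[
\int_N^\infty\Theta_N\frac{du}u\le\Theta_N(N)\int_N^\infty\exp\big(-(u-N)e^{-CN}\big)\frac{du}u\le C'N\,\Theta_N(N).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{higher}}
The operator $\Delta_p/\lambda$ is the Laplacian for the metric $\lambda\mu$, whose volume form is $\lambda^ddv$. Fix $x\in X$. For $x\in U$ put $b_N(x)=\psi(x)\,b(x,(Nx_1,\dots,Nx_m))$, and put $b_N(x)=0$ otherwise.

Near $x$ use the coordinates $w=\lambda^{1/2}(z-z(x))$, followed by a linear change that makes $\mu$ Euclidean at $x$ and the form defining $b_N(x)$ diagonal. A holomorphic change of frame makes $h_0(x)$ the identity and removes the pluriharmonic part of the $2$-jet of $\varphi_N$ at $x$. For $l\ge3$, the $l$-th $w$-derivatives of $\varphi_N$ are $O(N^{1+l-3l/2})=O(N^{-1/2})$. Together with (\ref{curv}), this shows that the coefficients of $\Delta_p/\lambda$ differ by $O(N^{-1/2})$ from those of $r$ copies of the model with $b=b_N(x)$. The estimate holds in every $C^l$ norm on every fixed $w$-ball, uniformly in $x$.

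Let $K_N(u,x)$ be the alternating sum, as in (\ref{hodge}), of the pointwise traces of the heat kernels of $\Delta_p/\lambda$ relative to $\lambda^ddv$. We use the standard locality properties of heat kernels under uniform bounds on the coefficients; see \cite{Gi}, \cite{Bi} and \cite[\S1.6]{MM}.
\begin{enumerate}
\item For $0<u\le1$, we have $K_N(u,x)=\sum_{l\le d}c_{l,N}(x)u^{l-d}+O(u)$, uniformly in $x$ and $N$.
\item The $c_{l,N}(x)$ are universal smooth functions of finitely many derivatives of the coefficients at $x$. So they differ by $O(N^{-1/2})$ from the coefficients of $r\vartheta(u;b_N(x))$.
\item For fixed $u$, finite propagation speed and Duhamel's formula give $K_N(u,x)-r\vartheta(u;b_N(x))\to0$, uniformly in $x$.
\end{enumerate}

Now integrate over $X$. As $N\to\infty$, the integral of a continuous function of $x$ and of the periodic variable $(Nx_1,\dots,Nx_m)$ tends to the integral of its mean over $y$. For smooth functions, such as $Z(0;\psi(x)b(x,y))$, the error is $O(1/N)$. The dimensions of the cohomology groups in (\ref{hodge}) do not depend on $N$, and $Z(s;0)=0$. Hence, by (2), the zeta function $\zeta_N$ of $\Theta_N$ satisfies
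\[
\zeta_N(0)=r\lambda^d\big(\mathcal Z(0)+O(N^{-1/2})\big).
\]
In formula (\ref{mellin}) for $\lambda^{-d}\zeta_N'(0)$ we may pass to the limit by dominated convergence. On $(0,1]$ this follows from (1)--(3), and on $[1,N]$ from (3) and Lemma \ref{tail}. The same lemma bounds the integral over $[N,\infty)$. Thus
\[
\zeta_N'(0)=r\lambda^d\big(\mathcal Z'(0)+o(1)+O(N^{m+1-d})\big).
\]
The zeta function of $\Delta_q$ on $B^q$ is $\lambda^{-s}\zeta_N(s)$. Therefore
\[
\log D_q(E,h_N)=rN^{3d}\big(3\mathcal Z(0)\log N-\mathcal Z'(0)+o(1)+O(N^{m+1-d})\big).
\]
If $d$ is even, then $m+1\le d$ and $\mathcal Z(0)>0$ by (\ref{goodZ}). If $d$ is odd, then $m+1<d$, $\mathcal Z(0)=0$ and $-\mathcal Z'(0)>0$. In both cases $D_q(E,h_N)\to\infty$. \qed

\begin{thebibliography}{99}
\bibitem{Be1} R. J. Berman, \emph{Analytic torsion, vortices and positive Ricci curvature}, arXiv:1006.2988.
\bibitem{Be2} R. J. Berman, \emph{Sharp asymptotics for Toeplitz determinants and convergence towards the Gaussian free field on Riemann surfaces}, arXiv:1106.4902.
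\bibitem{Bi} J.-M. Bismut, \emph{Demailly's asymptotic Morse inequalities: a heat equation proof}, J. Funct. Anal. 72 (1987).
\bibitem{BGS} J.-M. Bismut, H. Gillet and C. Soul\'e, \emph{Analytic torsion and holomorphic determinant bundles I--III}, Comm. Math. Phys. 115 (1988).
\bibitem{BV} J.-M. Bismut and E. Vasserot, \emph{The asymptotics of the Ray--Singer analytic torsion associated with high powers of a positive line bundle}, Comm. Math. Phys. 125 (1989).
\bibitem{DLM} X. Dai, K. Liu and X. Ma, \emph{On the asymptotic expansion of Bergman kernel}, J. Differential Geom. 72 (2006); arXiv:math/0404494.
\bibitem{Do1} S. K. Donaldson, \emph{A new proof of a theorem of Narasimhan and Seshadri}, J. Differential Geom. 18 (1983).
\bibitem{Do2} S. K. Donaldson, \emph{Infinite determinants, stable bundles and curvature}, Duke Math. J. 54 (1987).
\bibitem{Fa} H. Fang, \emph{On a multi-particle Moser--Trudinger inequality}, arXiv:math/0401210.
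\bibitem{Fr} M. P. Fry, \emph{Stability of QED}, arXiv:1108.4345.
\bibitem{Gi} P. B. Gilkey, \emph{Invariance Theory, the Heat Equation, and the Atiyah--Singer Index Theorem}, 2nd ed., CRC Press, 1995.
\bibitem{GS1} H. Gillet and C. Soul\'e, \emph{An arithmetic Riemann--Roch theorem}, Invent. Math. 110 (1992).
\bibitem{GS2} H. Gillet and C. Soul\'e, \emph{Upper bounds for regularized determinants}, Comm. Math. Phys. 199 (1998); arXiv:dg-ga/9711001.
\bibitem{Ha} M. Hajli, \emph{Sur une in\'egalit\'e fonctionnelle sur les vari\'et\'es toriques avec application \`a la torsion analytique holomorphe}, arXiv:1301.1798.
\bibitem{HE} W. Heisenberg and H. Euler, \emph{Folgerungen aus der Diracschen Theorie des Positrons}, Z. Phys. 98 (1936).
\bibitem{MM} X. Ma and G. Marinescu, \emph{Holomorphic Morse Inequalities and Bergman Kernels}, Progr. Math. 254, Birkh\"auser, 2007.
\bibitem{NS} M. S. Narasimhan and C. S. Seshadri, \emph{Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. 82 (1965).
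\bibitem{Qu} D. Quillen, \emph{Determinants of Cauchy--Riemann operators over a Riemann surface}, Funct. Anal. Appl. 19 (1985).
\bibitem{So} C. Soul\'e, \emph{A vanishing theorem on arithmetic surfaces}, Invent. Math. 116 (1994).
\end{thebibliography}
\end{document}
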